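\documentclass[a4paper,UKenglish,cleveref,autoref]{lipics-v2021}
\usepackage{algorithm}
\usepackage{algpseudocode}
\hideLIPIcs \nolinenumbers
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}

\title{Optimal Polyline Simplification in the Plane in Near-linear Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}
\ccsdesc[100]{Theory of computation~Computational Geometry}
\keywords{Polyline Simplification, Hausdorff Distance, Convex Hulls, Separating Lines}

\begin{document}
\maketitle

\begin{abstract}
Simplifying a curve is a classical problem in computational geometry.
We are given a planar polyline with $n$ vertices and a tolerance $\eps$.
A segment between two vertices is a \emph{shortcut} if it passes within distance $\eps$ of every vertex that it skips.
The task is to get from the first vertex to the last with as few shortcuts as possible.

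For the Euclidean distance, the best known bound is the $O(n^2)$ of Chan and Chin (ISAAC 1992).
For the vertical distance and $x$-monotone input, it is the $O(n^{4/3+\delta})$ of Agarwal and Varadarajan (DCG 2000).

We give an exact deterministic algorithm that takes $O(n\log^8 n)$ time.
It applies to every planar polyline, allows vertex weights, and handles the Euclidean, $L_1$, $L_\infty$ and vertical distances.
We start from an idea that Gæde, van der Hoog, Rotenberg and Stordalen (ESA 2025) use for learned indices: a line fits a set of points exactly when it separates two convex hulls.
We store two separating lines per vertex.
For any candidate shortcut, comparing two stored slopes shows that one of the two hulls can be ignored.
The remaining test reduces to lower envelopes of pseudo-lines.
\end{abstract}

\section{Introduction}
We study how \emph{separating lines} can speed up exact \emph{polyline simplification}.

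\subparagraph{Polyline simplification.}
Let $P=(p_1,\ldots,p_n)$ be a polyline in the plane and let $\eps\ge 0$.
A pair $i<j$ is a \emph{shortcut} if each of $p_i,\ldots,p_j$ lies within distance $\eps$ of the segment $p_ip_j$.
This is known as the \emph{tolerance zone} or \emph{local Hausdorff} criterion.
A \emph{simplification} is a sequence of shortcuts that leads from $1$ to $n$.
Imai and Iri~\cite{imai} formulate two problems:
\begin{itemize}
\item \texttt{min-\#}: given $\eps$, find a simplification with the fewest vertices.
\item \texttt{min-$\eps$}: given $h$, find the least $\eps$ that admits a simplification with at most $h$ vertices.
\end{itemize}
Both problems arise in cartography and in the compression of trajectories and time series.
The popular heuristic of Douglas and Peucker~\cite{douglas} does not guarantee an optimal result.

\subparagraph{Exact algorithms through the shortcut graph.}
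The shortcuts form an acyclic graph, and \texttt{min-\#} asks for a shortest path in it~\cite{imai}.
Melkman and O'Rourke~\cite{melkman} build this graph in $O(n^2\log n)$ time.
For each vertex they maintain a wedge of feasible directions.
Chan and Chin~\cite{chanchin} combine a forward and a backward wedge.
They solve \texttt{min-\#} in $O(n^2)$ time and \texttt{min-$\eps$} in $O(n^2\log n)$ time.
Later work reduces the space~\cite{chen} and tests a single shortcut in polylogarithmic time~\cite{daescu}.
To our knowledge, no $O(n^{2-\delta})$ bound with $\delta>0$ is known for the Euclidean distance.
There are conditional lower bounds, but they need high dimension~\cite{bringmann,buchin}.

Agarwal, Har-Peled, Mustafa and Wang~\cite{ahmw} point out the lack of a near-linear exact algorithm.
They give near-linear approximations instead, for monotone polylines and for the Fréchet distance.
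Their output is compared to the optimum for tolerance $\eps/2$.
Our first question is therefore:
\begin{quote}
``Can a planar polyline be simplified optimally in truly subquadratic time?''
\end{quote}

\subparagraph{Compressing the shortcut graph.}
The graph may have $\Theta(n^2)$ edges, so a faster algorithm cannot list them.
Agarwal and Varadarajan~\cite{av} use divide and conquer on the polyline, and cover the edges by complete bipartite graphs.
They obtain $O(n^{4/3+\delta})$ time, for any fixed $\delta>0$, for the vertical distance on $x$-monotone polylines and for a criterion based on $L_1$.
Their method has two limitations:
\begin{itemize}
\item It does not cover the Euclidean distance.
\item It relies on range searching with lines, which is the source of the exponent $4/3$.
\end{itemize}
This raises a second question, even for monotone input:
\begin{quote}
``Can a polyline be simplified optimally in near-linear time?''
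\end{quote}

\subparagraph{Intermezzo: fitting a line between two hulls.}
Gæde, van der Hoog, Rotenberg and Stordalen~\cite{gaede} maintain a piecewise-linear approximation of a dynamic sorted set.
Their segments need not end at data points, and their number is only approximately minimum.
Building on O'Rourke~\cite{orourke}, they shift the points down and up to obtain two convex hulls, which we call the \emph{floor} and the \emph{ceiling}.
A line fits the points if and only if it separates the floor from the ceiling.
Their test either produces such a line or declares the interval of points \emph{blocked}.

We use this idea with the line pinned to a vertex.
From each vertex, we extend an interval forwards for as long as it is not blocked, and keep the last separating line.
We do the same backwards.
These $2n$ lines need not contain any shortcut.
Nevertheless, they decide half of the shortcut test for all pairs of vertices at once.

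\subparagraph{Contribution and organization.}
We answer both questions positively.
We solve \texttt{min-\#} in $O(n\log^8 n)$ deterministic time for all planar polylines, under the Euclidean, $L_1$, $L_\infty$ and vertical distances (Theorem~\ref{thm:main}).
For integer coordinates, Euclidean \texttt{min-$\eps$} costs an extra factor that is linear in the bit length (Corollary~\ref{cor:mineps}).

Section~\ref{sec:test} shows that a comparison of two stored slopes removes the floor or the ceiling from the test.
Section~\ref{sec:predicates} implements the predicates that we need.
Section~\ref{sec:split} splits the remaining hull at a middle vertex.
One half then turns into a comparison of indices, and the other half into a comparison with a pseudo-line.
Section~\ref{sec:algorithm} evaluates these conditions in batches.

Apart from~\cite{gaede}, we borrow the wedges of~\cite{chanchin,melkman}, the recursion of~\cite{av}, multidimensional divide and conquer~\cite{bentley} and the Li Chao tree~\cite{lichao}.
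A related result is the output-sensitive algorithm of Ben-Moshe, Hall-Holt, Katz and Mitchell~\cite{benmoshe} for visibility between points in a simple polygon.
For monotone input and the vertical distance, shortcuts are visible pairs in a tube around $P$.
That algorithm lists these pairs, which we must avoid.

\section{Preliminaries}
\label{sec:prelim}

We write $p_k=(x_k,y_k)$, and $[i,j]$ for the set of indices $\{i,\ldots,j\}$.
We do not assume general position, and $P$ may cross itself or repeat vertices.
Every vertex $p_k$ has a real weight $w_k$.
We work on a real RAM with square roots, which are needed for tangents to circles.

\begin{definition}
A \emph{tolerance shape} $K$ is a closed disk centred at the origin, or a closed convex polygon with $O(1)$ vertices that contains the origin. The polygon may be a segment or a point.
A pair $i<j$ is a \emph{shortcut} if the segment $p_ip_j$ meets $p_k+K$ for all $k\in[i,j]$.
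A \emph{simplification} is a sequence $1=i_1<\dots<i_h=n$ in which consecutive indices form shortcuts. Its weight is $w_{i_1}+\dots+w_{i_h}$.
\end{definition}

\noindent
The Euclidean, $L_1$ and $L_\infty$ distances correspond to their balls of radius $\eps$.
The vertical distance corresponds to $K=\{0\}\times[-\eps,\eps]$.
Unit weights give \texttt{min-\#}.
Every pair $(i,i+1)$ is a shortcut, so a simplification exists.

\subparagraph{Envelopes from duels.}
Let $X$ be a set of at most $n$ real \emph{positions}.
An \emph{item} has a value in $\R\cup\{\pm\infty\}$ at every position.
In each application we say whether small or large values are better.
We use the following weak form of the property that two items cross only once.

\begin{definition}
A \emph{duel} of two items at $x\in X$ returns a winner and a side, left or right.
The winner must be at least as good as the loser at $x$ and at all positions on that side of $x$.
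\end{definition}

\begin{lemma}[Li Chao tree~\cite{lichao}]
\label{lem:lichao}
We can maintain a set of items under the following operations:
\begin{itemize}
\item \texttt{insert} adds an item. It uses $O(\log n)$ duels and changes one root-to-leaf path.
\item \texttt{candidates}$(x)$ returns, in $O(\log n)$ time, $O(\log n)$ items that include a best item at $x$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a balanced search tree with one node per position. Each node holds at most one item.
A new item starts at the root.
If it reaches an empty node, it stays there.
Otherwise, it duels with the item of that node, at the position of that node.
The winner stays.
The loser moves on to the child opposite to the returned side, and is dropped if there is no such child.

An item at a node serves the positions in the subtree of that node.
Whenever a loser stops serving a position, the winner serves that position and is at least as good there.
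So the search path of $x$ always holds a best item at $x$.
\end{proof}

\section{Testing whether a pair of vertices is a shortcut}
\label{sec:test}

For a point $p$ and a slope $\sigma\in\R$, let $p(\sigma)=p.y-\sigma\, p.x$.
This is the intercept of the line of slope $\sigma$ through $p$.
For an index interval $I$, we describe the floor and the ceiling by the continuous functions
\[
L_I(\sigma)=\max_{k\in I}p_k(\sigma)+\min_{z\in K}z(\sigma),
\qquad
U_I(\sigma)=\min_{k\in I}p_k(\sigma)+\max_{z\in K}z(\sigma).
\]
A line of slope $\sigma$ meets all regions $p_k+K$ with $k\in I$ if and only if its intercept is at least $L_I(\sigma)$ and at most $U_I(\sigma)$.
This is the separation condition of~\cite{gaede} in dual form.
We need a version for segments.

\begin{definition}
For a point $p$ and an interval $I$, let
\[
\cF(p,I)=\{\sigma\in\R : p(\sigma)<L_I(\sigma)\},\qquad
\cC(p,I)=\{\sigma\in\R : p(\sigma)>U_I(\sigma)\}.
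\]
Let $F^-(p,I)$ and $F^+(p,I)$ be the infimum and supremum of $\cF(p,I)$.
Define $C^-(p,I)$ and $C^+(p,I)$ likewise for $\cC(p,I)$.
Here $\inf\emptyset=+\infty$ and $\sup\emptyset=-\infty$.
A segment $pq$ \emph{clears the floor} of $I$ if $\cF(p,I)\cap\cF(q,I)=\emptyset$.
It \emph{clears the ceiling} of $I$ if $\cC(p,I)\cap\cC(q,I)=\emptyset$.
\end{definition}

\begin{observation}
\label{obs:monotone}
The sets $\cF(p,I)$ and $\cC(p,I)$ are open, and they can only grow when $I$ grows.
A segment $pq$ clears the floor of $I$ if and only if $\max\{p(\sigma),q(\sigma)\}\ge L_I(\sigma)$ for all $\sigma$.
Hence it clears the floor of $I\cup J$ if and only if it clears the floors of $I$ and $J$.
\end{observation}

\begin{lemma}
\label{lem:separation}
A pair $i<j$ is a shortcut if and only if $p_ip_j$ clears the floor and the ceiling of $[i,j]$.
\end{lemma}

\begin{proof}
The segment and $p_k+K$ are compact and convex.
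They are disjoint if and only if some line strictly separates them, and by compactness we can tilt that line so that it is not vertical.
A line of slope $\sigma$ with the segment strictly below it and $p_k+K$ strictly above it exists if and only if
\[
\max\{p_i(\sigma),p_j(\sigma)\}<p_k(\sigma)+\min_{z\in K}z(\sigma).
\]
This holds for some $k\in[i,j]$ if and only if $\sigma\in\cF(p_i,[i,j])\cap\cF(p_j,[i,j])$.
In the same way, lines with the segment above them correspond to the ceiling.
\end{proof}

The sets $\cF$ and $\cC$ may have many components, but only their extremes matter.
Call an ordered pair of points $(p,q)$ \emph{rightward} if $p.x<q.x$ or $p=q$.
In the second case we define the slope of $pq$ to be $0$.

\begin{lemma}
\label{lem:extremes}
Let $p$ and $q$ be points and let $I$ be an interval.
\begin{enumerate}
\item[(a)] If $F^+(p,I)\le F^-(q,I)$, then $pq$ clears the floor of $I$.
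If $C^+(q,I)\le C^-(p,I)$, then $pq$ clears the ceiling of $I$.
\item[(b)] Let $(p,q)$ be rightward with slope $\mu$.
If $pq$ clears the floor of $I$, then $F^+(p,I)\le\mu\le F^-(q,I)$.
If $pq$ clears the ceiling of $I$, then $C^+(q,I)\le\mu\le C^-(p,I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The sets are open, so any $\sigma\in\cF(p,I)\cap\cF(q,I)$ satisfies $F^-(q,I)<\sigma<F^+(p,I)$.
The same argument applies to the ceiling.

(b) If $p=q$, then clearing the floor (or ceiling) means that the corresponding set is empty, and the inequalities are trivial.
Otherwise, we use the identity
\begin{equation}
\label{eq:dual}
q(\sigma)-p(\sigma)=(\mu-\sigma)(q.x-p.x).
\end{equation}
Let $pq$ clear the floor.
For $\sigma\in\cF(p,I)$ we have $p(\sigma)<L_I(\sigma)\le q(\sigma)$, so $\sigma<\mu$.
For $\sigma\in\cF(q,I)$ we have $q(\sigma)<p(\sigma)$, so $\sigma>\mu$.
Now let $pq$ clear the ceiling.
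For $\sigma\in\cC(p,I)$ we have $p(\sigma)>U_I(\sigma)\ge q(\sigma)$, so $\sigma>\mu$.
For $\sigma\in\cC(q,I)$ we have $q(\sigma)>p(\sigma)$, so $\sigma<\mu$.
\end{proof}

\noindent
Part (a) does not require the pair to be rightward.
Our algorithm therefore never has to check this property.

\subparagraph{Two separating lines per vertex.}
We now pin the separating line to an end of the interval.

\begin{definition}
\label{def:witness}
An interval $I=[i,j]$ is \emph{forward-blocked} if no real $\sigma$ satisfies
\begin{equation}
\label{eq:forward}
F^+(p_i,I)\le\sigma\le C^-(p_i,I).
\end{equation}
It is \emph{backward-blocked} if no real $\sigma$ satisfies
\begin{equation}
\label{eq:backward}
C^+(p_j,I)\le\sigma\le F^-(p_j,I).
\end{equation}
Let $r_i$ be the largest index such that $[i,r_i]$ is not forward-blocked, and fix a slope $s_i$ that satisfies~\eqref{eq:forward} for this interval.
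Let $\ell_j$ be the smallest index such that $[\ell_j,j]$ is not backward-blocked, and fix a slope $t_j$ that satisfies~\eqref{eq:backward} for this interval.
We call $s_i$ and $t_j$ \emph{witnesses}.
\end{definition}

\noindent
These indices exist, because $K$ contains the origin and so $\cF(p_i,[i,i])=\cC(p_i,[i,i])=\emptyset$.
One may picture $s_i$ as the slope of a rightward ray from $p_i$ that meets the regions of $p_i,p_{i+1},\ldots$ for as long as possible.
Likewise, $t_j$ is the slope of a leftward ray from $p_j$ for the regions of $p_j,p_{j-1},\ldots$.

\begin{lemma}
\label{lem:witness}
Let $i<j$ and $I=[i,j]$.
\begin{enumerate}
\item[(a)] If $(i,j)$ is a shortcut and $(p_i,p_j)$ is rightward, then $j\le r_i$ and $i\ge\ell_j$.
\item[(b)] Let $j\le r_i$ and $i\ge\ell_j$.
If $s_i\ge t_j$, then $p_ip_j$ clears the ceiling of $I$.
If $s_i\le t_j$, then $p_ip_j$ clears the floor of $I$.
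\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemmas~\ref{lem:separation} and~\ref{lem:extremes}(b), the slope of $p_ip_j$ satisfies both~\eqref{eq:forward} and~\eqref{eq:backward}.

(b) We have $I\subseteq[i,r_i]$ and $I\subseteq[\ell_j,j]$.
By Observation~\ref{obs:monotone}, $s_i$ satisfies~\eqref{eq:forward} and $t_j$ satisfies~\eqref{eq:backward} for $I$.
If $s_i\ge t_j$, then
\[
C^+(p_j,I)\le t_j\le s_i\le C^-(p_i,I).
\]
If $s_i\le t_j$, then $F^+(p_i,I)\le s_i\le t_j\le F^-(p_j,I)$.
In both cases we apply Lemma~\ref{lem:extremes}(a).
\end{proof}

\subparagraph{Frames.}
We remove the remaining case distinctions by symmetry.
Rotate $P$ and $K$ together by $0^\circ$, $90^\circ$, $180^\circ$ and $270^\circ$, and choose witnesses in each of the four copies.
Then reflect each copy in the $x$-axis.
This reflection replaces $\cF(p,I)$ by $-\cC(p,I)$ and $\cC(p,I)$ by $-\cF(p,I)$.
So it preserves $r_i$ and $\ell_j$, and we take $-s_i$ and $-t_j$ as the witnesses of the reflected copy.
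We call these eight copies, with their witnesses, the \emph{frames}.
All frames have the same shortcuts.

\begin{observation}
\label{obs:frames}
For all $i<j$, there is a frame in which $(p_i,p_j)$ is rightward and $s_i\ge t_j$.
\end{observation}

\noindent
Indeed, some rotation makes the pair rightward.
The reflection keeps it rightward and reverses the order of the witnesses.

\section{Geometric predicates}
\label{sec:predicates}

Our algorithm accesses the geometry of a frame through three functions.
Below, $I$ is an index interval, $a\in\R\cup\{\pm\infty\}$, $p$ is a vertex of $P$, and $x\in\{x_1,\ldots,x_n\}$.
\begin{itemize}
\item \texttt{height}$(I,a,x)$ returns $\Phi(I,a,x)=\sup\{\sigma x+L_I(\sigma) : \sigma\in\R,\ \sigma<a\}$.
\item \texttt{compare}$(p,I,a)$ decides whether $a\le F^-(p,I)$, and whether $F^+(p,I)\le a$.
\item \texttt{extremes}$(p,I)$ returns $F^-(p,I)$, $F^+(p,I)$, $C^-(p,I)$ and $C^+(p,I)$.
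\end{itemize}

\begin{lemma}
\label{lem:height}
After $O(n\log^2 n)$ preprocessing, \texttt{height} takes $O(\log^2 n)$ time.
\end{lemma}

\begin{proof}
For $a=-\infty$ we return $-\infty$, so let $a>-\infty$.
Let $T_\sigma(u)=\sigma u+\min_{z\in K}z(\sigma)$ be the lower tangent of $K$ with slope $\sigma$.
Let $\psi(u)=\min\{y:(u,y)\in K\}$, with $\psi(u)=+\infty$ outside the projection $[\alpha,\beta]$ of $K$ onto the $x$-axis.
Since $K$ is compact and convex, $\psi=\sup_\sigma T_\sigma$.
By the definition of $L_I$,
\[
\Phi(I,a,x)=\max_{k\in I}\Bigl(y_k+\sup_{\sigma<a}T_\sigma(x-x_k)\Bigr).
\]

Suppose that $a$ is finite, and let $T_a$ touch $K$ at abscissa $u_a$.
Then $T_\sigma(u_a)\le T_a(u_a)$ for all $\sigma$.
So for $u\ge u_a$ the tangents with $\sigma<a$ are at most $T_a(u)$.
For $u\le u_a$ the tangents with $\sigma\ge a$ are at most $T_a(u)$.
Moreover, $T_\sigma(u)$ tends to $T_a(u)$ as $\sigma$ tends to $a$.
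Hence $\sup_{\sigma<a}T_\sigma(u)$ equals $T_a(u)$ for $u\ge u_a$, and $\psi(u)$ for $u\le u_a$.
Using $T_a\le\psi$, we obtain
\begin{equation}
\label{eq:height}
\Phi(I,a,x)=\max\Bigl\{\,ax+L_I(a),\ \max_{k\in I,\ x_k\ge x-u_a}\bigl(y_k+\psi(x-x_k)\bigr)\Bigr\}.
\end{equation}
For $a=+\infty$, the first term is absent and the second ranges over all $k\in I$.

Regard each $k$ as an item with value $v_k(x)=y_k+\psi(x-x_k)$, where large values are better.
A duel of $k$ and $k'$ with $x_k\le x_{k'}$ takes constant time:
\begin{itemize}
\item If $x<x_{k'}+\alpha$, then $v_{k'}=+\infty$ at $x$ and to its left. So $k'$ wins on the left.
\item Otherwise, if $x>x_k+\beta$, then $v_k=+\infty$ at $x$ and to its right. So $k$ wins on the right.
\item Otherwise, $x_{k'}+\alpha\le x\le x_k+\beta$. On this range $v_k-v_{k'}$ is finite and non-decreasing, since $\psi$ is convex.
Left of the range $v_{k'}=+\infty$, and right of it $v_k=+\infty$.
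So $k$ wins on the right if $v_k(x)\ge v_{k'}(x)$, and else $k'$ wins on the left.
\end{itemize}

Build a balanced tree over $[1,n]$.
Each node stores the upper convex hull of its vertices.
It also inserts its items, by decreasing $x_k$, into a Li Chao tree over $\{x_1,\ldots,x_n\}$.
We keep all versions of these trees by path copying, starting from one shared empty tree.
This takes $O(n\log^2n)$ time and space.

A query splits $I$ into $O(\log n)$ nodes.
At each node, a binary search on the hull gives the first term of~\eqref{eq:height}.
For the second term we locate the version that holds exactly the items with $x_k\ge x-u_a$, and evaluate \texttt{candidates}$(x)$.
We spend $O(\log n)$ time per node.
\end{proof}

\begin{lemma}
\label{lem:predicates}
After $O(n\log^2 n)$ preprocessing, \texttt{compare} takes $O(\log^2n)$ time and \texttt{extremes} takes $O(\log^3 n)$ time.
\end{lemma}

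\begin{proof}
Reflection in the $y$-axis negates $\cF(p,I)$, and reflection in the $x$-axis turns it into $-\cC(p,I)$.
We build Lemma~\ref{lem:height} on the reflected copies too, so it suffices to treat $F^-$.
We have $a\le F^-(p,I)$ if and only if $p(\sigma)\ge L_I(\sigma)$ for all $\sigma<a$. That is,
\begin{equation}
\label{eq:compare}
a\le F^-(p,I)\iff p.y\ge\Phi(I,a,p.x).
\end{equation}
This gives \texttt{compare}.

The value $F^-(p,I)$ is the minimum of $F^-(p,J)$ over the $O(\log n)$ node intervals $J$ that form $I$.
Fix $J$.
Let $e_1<\dots<e_g$ be the edge slopes of its upper hull, and put $e_0=-\infty$ and $e_{g+1}=+\infty$.
A binary search finds the largest $c\le g$ with $e_c\le F^-(p,J)$.
By~\eqref{eq:compare}, each step queries one node and takes $O(\log n)$ time.
Since $\cF(p,J)$ is open, $F^-(p,J)$ is the infimum of $\cF(p,J)\cap(e_c,e_{c+1})$.
On this range of slopes, a single hull vertex attains $\max_{k\in J}p_k(\sigma)$.
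The inequality $p(\sigma)<L_J(\sigma)$ then has constant size, and we solve it in constant time.
\end{proof}

\begin{corollary}
\label{cor:witness}
We can compute all values $r_i$, $s_i$, $\ell_j$ and $t_j$ in $O(n\log^4n)$ time.
\end{corollary}

\begin{proof}
By Observation~\ref{obs:monotone}, a forward-blocked interval stays so when its right end increases.
So a binary search with \texttt{extremes} finds $r_i$ and $s_i$.
We find $\ell_j$ and $t_j$ symmetrically.
\end{proof}

\section{Splitting the floor at a middle vertex}
\label{sec:split}

Fix a frame and an index $m$.
Throughout this section, $i\le m<j$.
We define
\[
a_i=F^+(p_i,[i,m]),\qquad b_j=F^-(p_j,[m+1,j]).
\]
The two halves of the floor give two conditions on the pair $(i,j)$.
For a \emph{pivot} $\pi\in\R\cup\{\pm\infty\}$, we also consider the versions in which $\pi$ replaces $a_i$ or $b_j$:
\begin{align*}
\textsc{Left}:&\quad a_i\le F^-(p_j,[i,m]), &
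\textsc{Right}:&\quad F^+(p_i,[m+1,j])\le b_j,\\
\textsc{Left}_\pi:&\quad \pi\le F^-(p_j,[i,m]), &
\textsc{Right}_\pi:&\quad F^+(p_i,[m+1,j])\le \pi.
\end{align*}

\begin{definition}
\label{def:certificate}
A pivot $\pi$ \emph{certifies} $(i,j)$ if $a_i\le\pi\le b_j$, $s_i\ge t_j$, $r_i\ge j$, $i\ge\ell_j$, and at least one of the following holds:
\begin{itemize}
\item Type 1: \textsc{Left} and $\textsc{Right}_\pi$.
\item Type 2: $\textsc{Left}_\pi$ and \textsc{Right}.
\end{itemize}
\end{definition}

\begin{lemma}
\label{lem:certificate}
Every certified pair is a shortcut.
Conversely, let $(i,j)$ be a shortcut such that $(p_i,p_j)$ is rightward and $s_i\ge t_j$.
Then $a_i\le b_j$, and every $\pi$ with $a_i\le\pi\le b_j$ certifies $(i,j)$.
\end{lemma}

\begin{proof}
Let $\pi$ certify $(i,j)$.
Since $a_i\le\pi\le b_j$, $\textsc{Left}_\pi$ implies \textsc{Left} and $\textsc{Right}_\pi$ implies \textsc{Right}.
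So \textsc{Left} and \textsc{Right} hold for both types.
By Lemma~\ref{lem:extremes}(a), $p_ip_j$ clears the floors of $[i,m]$ and $[m+1,j]$, and thus the floor of $[i,j]$.
It clears the ceiling by Lemma~\ref{lem:witness}(b).
By Lemma~\ref{lem:separation}, $(i,j)$ is a shortcut.

For the converse, Lemma~\ref{lem:witness}(a) gives $r_i\ge j$ and $i\ge\ell_j$.
Let $\mu$ be the slope of $p_ip_j$.
The segment clears the floors of both halves, so Lemma~\ref{lem:extremes}(b) gives
\[
a_i\le\mu\le F^-(p_j,[i,m])\qquad\text{and}\qquad F^+(p_i,[m+1,j])\le\mu\le b_j.
\]
Hence $a_i\le b_j$, and \textsc{Left} and \textsc{Right} hold.
If $\pi\ge\mu$, then $\textsc{Right}_\pi$ holds.
If $\pi\le\mu$, then $\textsc{Left}_\pi$ holds.
\end{proof}

By Observation~\ref{obs:monotone}, the conditions with a pivot are comparisons of indices:

\begin{observation}
\label{obs:threshold}
Fix $\pi$.
For each $i$ there is an index $\rho_i\ge m$ such that $\textsc{Right}_\pi$ holds if and only if $j\le\rho_i$.
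For each $j$ there is an index $\lambda_j\le m+1$ such that $\textsc{Left}_\pi$ holds if and only if $i\ge\lambda_j$.
A binary search with \texttt{compare} finds either index in $O(\log^3n)$ time.
\end{observation}

Each type now has just one condition that is not a comparison of precomputed numbers.
We show that both of these conditions admit duels.
By~\eqref{eq:compare}, \textsc{Left} says that $f_i(x_j)\le y_j$, where $f_i(x)=\Phi([i,m],a_i,x)$.

\begin{lemma}
\label{lem:duelleft}
Give item $i$ the value $f_i(x)$ at position $x\in\{x_1,\ldots,x_n\}$, where small values are better.
A duel takes $O(\log^2n)$ time.
\end{lemma}

\begin{proof}
Let $i<i'\le m$, and write $L=L_{[i,m]}$ and $L'=L_{[i',m]}$. Then $L\ge L'$.
If $a_i\ge a_{i'}$, then $f_{i'}\le f_i$ everywhere, and $i'$ wins on either side.

Let $a_i<a_{i'}$.
We claim that $f_i(x)<f_{i'}(x)$ implies $f_i(x')<f_{i'}(x')$ for all $x'\ge x$.
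Choose $\sigma<a_{i'}$ with $\sigma x+L'(\sigma)>f_i(x)$.
Then $\sigma\ge a_i$, for otherwise $f_i(x)\ge\sigma x+L(\sigma)\ge\sigma x+L'(\sigma)$.
So $f_i$ is a supremum of linear functions whose slopes are less than $\sigma$. Therefore
\[
f_i(x')\le f_i(x)+\sigma(x'-x)<\sigma x'+L'(\sigma)\le f_{i'}(x').
\]

The duel evaluates both items at $x$ with \texttt{height}.
If $f_i(x)<f_{i'}(x)$, then $i$ wins on the right by the claim.
Otherwise, $i'$ wins on the left by its contrapositive.
\end{proof}

The condition \textsc{Right} says that $g_i(j)\le b_j$, where $g_i(j)=F^+(p_i,[m+1,j])$.
This time, the positions are indices.

\begin{lemma}
\label{lem:duelright}
Give item $i$ the value $g_i(j)$ at position $j>m$, where small values are better.
A duel takes $O(\log^2n)$ time.
\end{lemma}

\begin{proof}
Write $\cF_i(j)=\cF(p_i,[m+1,j])$, and consider a duel of $i$ and $i'$ at $j$.
If $x_i=x_{i'}$ and, say, $y_i\ge y_{i'}$, then $\cF_i(j')\subseteq\cF_{i'}(j')$ for all $j'$. So $i$ wins on either side.

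Otherwise, let $x_i<x_{i'}$ and let $\mu$ be the slope of $p_ip_{i'}$.
By~\eqref{eq:dual}, we have $p_i(\sigma)\le p_{i'}(\sigma)$ for $\sigma\le\mu$, and $p_i(\sigma)\ge p_{i'}(\sigma)$ for $\sigma\ge\mu$.
Thus, for every $j'$,
\begin{equation}
\label{eq:inclusions}
\cF_{i'}(j')\cap(-\infty,\mu]\subseteq\cF_i(j')
\qquad\text{and}\qquad
\cF_i(j')\cap[\mu,\infty)\subseteq\cF_{i'}(j').
\end{equation}
We use \texttt{compare} to test whether $g_{i'}(j)\le\mu$.
Recall that $g_{i'}$ is non-decreasing.

Suppose that $g_{i'}(j)\le\mu$, and let $j'\le j$.
Then $\cF_{i'}(j')\subseteq(-\infty,\mu]$.
The first inclusion of~\eqref{eq:inclusions} gives $g_{i'}(j')\le g_i(j')$. So $i'$ wins on the left.

Suppose that $g_{i'}(j)>\mu$, and let $j'\ge j$. Then $g_{i'}(j')>\mu$.
By the second inclusion, every element of $\cF_i(j')$ is less than $\mu$ or lies in $\cF_{i'}(j')$.
Hence $g_i(j')\le g_{i'}(j')$, and $i$ wins on the right.
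\end{proof}

\section{From certificates to an optimal simplification}
\label{sec:algorithm}

Let $d_j$ be the minimum weight of a simplification of $(p_1,\ldots,p_j)$. Then $d_1=w_1$ and
\begin{equation}
\label{eq:dp}
d_j=w_j+\min\{d_i : (i,j)\text{ is a shortcut}\}.
\end{equation}
We evaluate these minima in batches.

\subparagraph{A batched search.}
Consider a set $R$ of weighted items that admit duels, and a set $Q$ of queries.
Every item and every query has three numerical keys.
Every query also has a position and a bound.
An item \emph{matches} a query if:
\begin{itemize}
\item each key of the item is at least the corresponding key of the query, and
\item the value of the item at the query's position is at most the query's bound.
\end{itemize}

\begin{lemma}
\label{lem:batch}
Let $N=|R|+|Q|\le n$.
Suppose that a duel, and a comparison of a value with a bound, each take $O(\log^2n)$ time.
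In $O(N\log^6n)$ time we can find, for every query, a lightest matching item or report that there is none.
\end{lemma}

\begin{proof}
We first decide for every query whether some item matches.
We show by induction that with $c\le 3$ keys this takes $O(N\log^{c+2}n)$ time.
Sort $R\cup Q$ by decreasing last key, with items before queries in case of a tie.
An item satisfies a query's condition on this key if and only if it precedes the query.

For $c=1$, scan the list and insert the items into a Li Chao tree over the positions of the queries.
At a query, compare all items in \texttt{candidates} with its bound.
This takes $O(N\log^3n)$ time.
For $c>1$, cut the list in the middle and recurse on both halves.
Across the cut, only items of the first half can match queries of the second half.
For these we drop the last key and apply the induction hypothesis.
The recursion has $O(\log n)$ levels, which gives the claimed bound.

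To find lightest matches, split $R$ by weight into a lighter and a heavier half.
Run the decision procedure on the lighter half.
Queries that have a match recurse with the lighter half, and all others recurse with the heavier half.
When one item remains, we test it directly.
There are $O(\log n)$ levels, and on each level the instances have total size at most $N$.
\end{proof}

\begin{lemma}
\label{lem:relax}
Let $u\le m<v$ and $N=v-u+1$, and suppose that $d_u,\ldots,d_m$ are known.
In $O(N\log^7n)$ time we can find, for every $j\in[m+1,v]$, a shortcut $(i,j)$ with $i\in[u,m]$ that minimises $d_i$, or report that there is none.
\end{lemma}

\begin{proof}
We process each of the eight frames as follows.
Compute all $a_i$ and $b_j$ with \texttt{extremes}, and build a balanced search tree with one node for each distinct value among them.
For the node with value $\pi$, define
\begin{align*}
R_\pi&=\{i\in[u,m] : a_i\le\pi\text{ and $a_i$ is in the subtree of }\pi\},\\
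Q_\pi&=\{j\in[m+1,v] : b_j\ge\pi\text{ and $b_j$ is in the subtree of }\pi\}.
\end{align*}
These sets have total size $O(N\log n)$.
If $a_i\le b_j$, then $(i,j)\in R_\pi\times Q_\pi$ for the lowest common ancestor $\pi$ of $a_i$ and $b_j$.

For each $\pi$, compute the indices $\rho_i$ and $\lambda_j$ of Observation~\ref{obs:threshold} for $i\in R_\pi$ and $j\in Q_\pi$.
Then apply Lemma~\ref{lem:batch} twice to $R_\pi$ and $Q_\pi$, with weights $d_i$ and the following data:
\begin{center}
\begin{tabular}{llllll}
\hline
Type & Keys of $i$ & Keys of $j$ & Value of $i$ & Position of $j$ & Bound of $j$\\
\hline
1 & $(s_i,\ \min\{r_i,\rho_i\},\ i)$ & $(t_j,\ j,\ \ell_j)$ & $f_i$ & $x_j$ & $y_j$\\
2 & $(s_i,\ r_i,\ i)$ & $(t_j,\ j,\ \max\{\ell_j,\lambda_j\})$ & $g_i$ & $j$ & $b_j$\\
\hline
\end{tabular}
\end{center}
Lemmas~\ref{lem:duelleft} and~\ref{lem:duelright} supply the duels, and \texttt{compare} tests a value against a bound.
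All pairs in $R_\pi\times Q_\pi$ satisfy $a_i\le\pi\le b_j$.
So $i$ matches $j$ in a call if and only if $\pi$ certifies $(i,j)$ with the type of that call.

For each $j$ we return the lightest match over all frames, pivots and types.
By Lemma~\ref{lem:certificate}, every match is a shortcut.
Conversely, consider a shortcut $(i,j)$ with $i\in[u,m]$ and $j\in[m+1,v]$, and take the frame of Observation~\ref{obs:frames}.
By Lemma~\ref{lem:certificate}, $a_i\le b_j$ in this frame, and the lowest common ancestor of these values certifies $(i,j)$.
So $i$ matches $j$ in some call, and the returned minimum is correct.

The calls have total size $O(N\log n)$ and take $O(N\log^7n)$ time.
All other steps take $O(N\log^4n)$ time.
\end{proof}

\begin{algorithm}[h]
\caption{\texttt{simplify}(\texttt{index} $u$, \texttt{index} $v$)}
\label{alg:simplify}
\begin{algorithmic}[1]
\If{$u<v$}
\State $m\gets\lfloor(u+v)/2\rfloor$
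\State \texttt{simplify}$(u,m)$
\ForAll{shortcuts $(i,j)$ returned by Lemma~\ref{lem:relax} for $(u,m,v)$}
\If{$D[i]+w_j<D[j]$}
\State $D[j]\gets D[i]+w_j$ and $\mathit{pred}[j]\gets i$
\EndIf
\EndFor
\State \texttt{simplify}$(m+1,v)$
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:main}
Let $P$ be a planar polyline with $n$ weighted vertices, and let $K$ be a tolerance shape.
A simplification of minimum weight can be computed deterministically in $O(n\log^8n)$ time and $O(n\log^2n)$ space.
In particular, this solves \texttt{min-\#} for the Euclidean, $L_1$, $L_\infty$ and vertical distances.
\end{theorem}

\begin{proof}
Build the predicates and witnesses of all frames in $O(n\log^4 n)$ time (Lemma~\ref{lem:predicates} and Corollary~\ref{cor:witness}).
Set $D[1]=w_1$ and $D[j]=\infty$ for $j>1$, and run Algorithm~\ref{alg:simplify} on $(1,n)$.

We maintain the following invariant.
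When \texttt{simplify}$(u,v)$ starts, each $D[j]$ with $j\in[u,v]$ and $j>1$ equals the minimum of $d_i+w_j$ over all shortcuts $(i,j)$ with $i<u$.
When it ends, $D[j]=d_j$ for all $j\in[u,v]$.
For $u=v$, the second statement follows from the first by~\eqref{eq:dp}.
For $u<v$, the first recursive call inherits the starting condition and computes $d_u,\ldots,d_m$.
By Lemma~\ref{lem:relax}, the loop then establishes the starting condition of the second call.
At the end, the pointers $\mathit{pred}$ trace an optimal simplification back from $n$.

The recursion has $O(\log n)$ levels, and each takes $O(n\log^7n)$ time.
The structures of Lemma~\ref{lem:height} dominate the space.
\end{proof}

\begin{corollary}
\label{cor:mineps}
Let $P$ have integer coordinates between $0$ and $M$, where $M\ge2$, and let $h\ge2$.
Then Euclidean \texttt{min-$\eps$} can be solved exactly in $O(n\log^8n\log M)$ time.
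\end{corollary}

\begin{proof}
The squared error of a simplification is the squared distance from a vertex to a segment between two vertices.
It is a rational number of at most $2M^2$, with denominator at most $2M^2$.
Two distinct such numbers differ by at least $1/(4M^4)$.

We bisect on $\eps^2$, starting from the range from $0$ to $2M^2$.
In each step, Theorem~\ref{thm:main} decides whether $h$ vertices suffice.
After $O(\log M)$ steps, the optimal squared error lies in a range of length less than $1/(4M^4)$ whose upper end is feasible.
The simplification computed for this upper end has at most $h$ vertices, and its squared error lies in the same range.
So it is optimal.
\end{proof}

\section{Conclusion}
We applied the view of line fitting as hull separation~\cite{gaede,orourke} to the following question:
\begin{quote}
``Can a polyline be simplified optimally in near-linear time?''
\end{quote}
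For the local Hausdorff criterion in the plane, the answer is yes.
A shortcut across a middle vertex has to clear four hulls: a floor and a ceiling on either side.
The stored separating lines dispose of two of them, and a pivot disposes of the third.
The last one needs only a lower envelope, so we never have to cover the shortcut graph by complete bipartite graphs.

\subparagraph{From min-\# to min-$\eps$.}
Our bound for \texttt{min-$\eps$} depends on the bit length of the coordinates.
We do not obtain a near-linear bound for that problem on arbitrary real input.

\subparagraph{Closing thoughts.}
Our result is asymptotic.
We have not implemented the algorithm, and it would need fewer logarithmic factors to compete with the quadratic one on inputs of ordinary size.
The local Fréchet criterion, for which a near-quadratic algorithm is known in the plane~\cite{storandt}, also requires a shortcut to visit the regions in order.
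This couples the two halves in Section~\ref{sec:split}, and we leave open whether it too admits a near-linear algorithm.

\end{document}
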